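# Invariant forms and normal subgroups of the mapping class group on compact character varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** The mapping class group of a closed surface of genus at least two acts on the character variety of any compact connected Lie group $G$. We prove Goldman's conjecture that the only measurable differential forms invariant under this action are the polynomials in the natural symplectic forms. When $G$ is semisimple we prove that the same holds for every infinite normal subgroup. In particular all these subgroups, including all the terms of the Johnson filtration, act ergodically. The proofs treat each Dehn twist as an integrable map with Lie symmetries and study its rotation vector.

*2020 Mathematics Subject Classification:* 57K20, 37A25, 53D30.

*Keywords:* Mapping class group, character variety, Dehn twist, Lie symmetry, rotation vector, ergodicity.

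## 1. Introduction and main results

### 1.1 The action of the mapping class group

Goldman's paper [G3] is the starting point of the ergodic theory of character varieties. Let $\Sigma$ be a closed oriented surface of genus $g\ge2$, with fundamental group $\pi$ and mapping class group $\Gamma$. Let $G$ be a compact connected Lie group with Lie algebra $\mathfrak g$. The group $\Gamma$ acts on each connected component $X$ of $\mathrm{Hom}(\pi,G)/G$.

Every invariant symmetric bilinear form $q$ on $\mathfrak g$ defines, by cup product, a $\Gamma$-invariant 2-form $\omega_q$ on the smooth part of $X$ [G1]. An invariant inner product gives a symplectic form $\omega$, and hence an invariant probability measure $\mu$. Goldman proved that $\mu$ is ergodic when $G$ is locally a product of copies of $SU(2)$ and $U(1)$. Pickrell and Xia [PX] proved it for every $G$.

This paper deals with two problems that arise from that theorem.

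The first is Goldman's conjecture [G4, §2] that the forms $\omega_q$ generate the algebra of $\Gamma$-invariant measurable differential forms. Ergodicity is the case of degree zero. We are not aware of a proof in the intermediate degrees.

The second asks which normal subgroups of $\Gamma$ still act ergodically. Funar and Marché [FuM] proved ergodicity of the Johnson kernel for $G=SU(2)$, and Bouilly [Bo] proved ergodicity of the Torelli group for semisimple $G$. For $G=SU(2)$ and an arbitrary non-central normal subgroup, Marché and Wolff [MW] proved the weaker property that almost every orbit is dense.

We settle both problems.

**Theorem 1.** *Let $G$ be a compact connected Lie group, let $g\ge2$, and let $X$ be a connected component of $\mathrm{Hom}(\pi,G)/G$.*

*(i) Every $\Gamma$-invariant measurable differential form on $X$ is almost everywhere equal to a polynomial, with constant coefficients, in the forms $\omega_q$.*

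*(ii) If $G$ is semisimple and $N$ is an infinite normal subgroup of $\Gamma$, the same is true of every $N$-invariant measurable differential form.*

*(iii) Under the hypotheses of (ii), the action of $N$ on $(X,\mu)$ is ergodic and weakly mixing.*

Neither hypothesis in (ii) can be removed. A finite group cannot act ergodically on a non-atomic space, and the Torelli group acts trivially on $\mathrm{Hom}(\pi,G/[G,G])$. Part (iii) applies to every term of the Johnson filtration and to the normal closure of any element of infinite order. It also extends the density theorem of [MW] to all semisimple $G$.

In Section 1.2 we state three results on Dehn twists and deduce Theorem 1 from them. Section 2 collects properties of generic representations. The three results are proved in Sections 3, 4 and 5. One computation is left to the Appendix.

### 1.2 Dehn twists as integrable maps

Our approach follows the one used by Cima, Gasull and Mañosa [CGM] for the third order Lyness recurrence. A *Lie symmetry* of a map $F$ is a vector field $Y$ with $Y\circ F=DF\cdot Y$. They observe that on an invariant closed orbit of $Y$ the map is a time map of the flow, hence a rotation [CGM, Theorem 18]. They then use that the rotation number is analytic, so that it can be tested at special points.

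For Dehn twists the corresponding flows were found by Goldman [G2], and they were used to prove ergodicity in [G3, GX]. Here we need two further steps:

1. We show that the derivatives of the rotation vectors generate all the symplectic directions that one can expect.
2. We show that the rotation vectors of two intersecting curves are rationally independent, and use this to separate the two twists.

**Notation.** Write $\mathfrak g=\mathfrak z\oplus\mathfrak g_1\oplus\dots\oplus\mathfrak g_s$, with $\mathfrak z$ the centre and the $\mathfrak g_i$ simple. Fix an invariant inner product $\langle\,,\rangle$ and a maximal torus $T$ of dimension $r$, with Lie algebra $\mathfrak t=\mathfrak z\oplus\mathfrak t_1\oplus\dots\oplus\mathfrak t_s$. For $h\in G$ let $\mathfrak g^h$ be the fixed space of $\mathrm{Ad}_h$. We call $h$ *regular* if $\dim\mathfrak g^h=r$. We use the presentation
$$\pi=\Big\langle a_1,b_1,\dots,a_g,b_g\ \Big|\ \prod_i[a_i,b_i]\Big\rangle,\qquad [a,b]=aba^{-1}b^{-1}.$$
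A representation $\rho$ is *irreducible* if the fixed space of $\mathrm{Ad}\,\rho(\pi)$ is $\mathfrak z$. We rely on the following known facts.

**(A)** [AB, G1, R] The components of $\mathrm{Hom}(\pi,G)$ are labelled by the element $z\in\pi_1([G,G])$ obtained by computing $\prod_i[\rho(a_i),\rho(b_i)]$ in the universal cover of $[G,G]$. In each component the irreducible representations form an open, dense, connected real analytic manifold $R$. Its tangent space at $\rho$ is the space of cocycles $u:\pi\to\mathfrak g$, where $u(xy)=u(x)+\mathrm{Ad}_{\rho(x)}u(y)$.

**(B)** [PX] The action of $\Gamma$ on $(X,\mu)$ is ergodic.

We discard a null set and regard $X$ as the manifold of principal $G$-orbits in $R$. A subset of $X$ is $\mu$-null exactly when its preimage in $R$ is Lebesgue null. At $x=[\rho]$ we have
$$T_xX=H^1(\pi,\mathfrak g)=H_0\oplus H_1\oplus\dots\oplus H_s,\qquad H_0=H^1(\Sigma,\mathbb R)\otimes\mathfrak z,\quad H_i=H^1(\pi,\mathfrak g_i).$$

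Let $\mathfrak a$ be the set of $H$ in the open positive Weyl chamber such that $H$ is the unique shortest logarithm of $\exp H$ in $\mathfrak t$. The map $(kT,H)\mapsto k\exp(H)k^{-1}$ is an analytic diffeomorphism from $G/T\times\mathfrak a$ onto an open set $G_0$ of regular elements, of full Haar measure.

A *curve* will be an isotopy class of oriented nonseparating simple closed curves, and $i(c,d)$ is the geometric intersection number. The group $\Gamma$ permutes the curves transitively and is generated by the Dehn twists $F_c$ about them. For these and other standard facts on surfaces we refer to [FaM].

**The symmetries of a twist.** Let $X_c$ be the open set where $\rho(c)\in G_0$. It has full measure by Lemma 7 below. On $X_c$ write $\rho(c)=k\exp(\theta_c)k^{-1}$ with $\theta_c\in\mathfrak a$. The map $\theta_c$ is analytic, and
$$d\theta_c[u]=\mathrm{pr}_{\mathfrak t}\,\mathrm{Ad}_{k^{-1}}u(c).\tag{1}$$

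Cutting the flat bundle along $c$ and regluing it by $ktk^{-1}$, with $t\in T$, defines an action $\tau^c$ of $T$ on $X_c$ that preserves $\theta_c$. For $c=a_1$ it replaces $\rho(b_1)$ by $\rho(b_1)ktk^{-1}$ and fixes the other generators. Let $Y_c\xi$ be the vector field generated by $\xi\in\mathfrak t$.

**(C)** [G2] With a suitable sign convention for $\omega$,
$$\omega(Y_c\xi,v)=\langle\xi,d\theta_c\,v\rangle.\tag{2}$$
In particular $\tau^c$ preserves $\mu$.

The twist $F_{a_1}$ replaces $\rho(b_1)$ by $\rho(b_1)\rho(a_1)$. Hence the fields $Y_c\xi$ are Lie symmetries of $F_c$, and $F_c$ rotates each $\tau^c$-orbit with rotation vector $\theta_c$. Explicitly, with $t=\exp(n\theta_c(x))$,
$$F_c^n(x)=\tau^c_t(x),\qquad (DF_c^n)_x=(D\tau_t^c)_x\circ(\mathrm{Id}+nL_c),\qquad L_c:=Y_c\circ d\theta_c.\tag{3}$$
We call $L_c$ the *shear* of $c$. It belongs to $\mathfrak{sp}(T_xX)$, satisfies $L_c^2=0$, and commutes with $D\tau^c_t$. It acts on forms as a derivation, written $\Omega\mapsto L_c\Omega$.

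Step 1 is the following result, proved in Section 3.

**Theorem 2.** *For almost every $x$, the Lie algebra generated by the shears of all curves contains $\mathfrak{sp}(H_1),\dots,\mathfrak{sp}(H_s)$ and the subalgebra $\mathfrak{sp}(H^1(\Sigma,\mathbb R))\otimes\mathrm{Id}$ acting on $H_0$.*

Step 2 is proved in Section 4. We write $\Gamma_c$ for the stabilizer of $c$.

**Theorem 3.** *Let $G$ be semisimple and let $c,d$ be curves with $i(c,d)>0$. For almost every $x$:*

*(i) the pair $(\exp\theta_c(x),\exp\theta_d(x))$ generates a dense subgroup of $T\times T$;*

*(ii) if $\xi\in\mathfrak t$ and $d\theta_e(Y_c\xi)=0$ at $x$ for all $e\in\Gamma_c\cdot d$, then $\xi=0$.*

Section 5 turns this into information on invariant forms.

**Theorem 4.** *Let $\Omega$ be a measurable differential form on $X$ and let $c$ be a curve.*

*(i) If $F_c^*\Omega=\Omega$, then $L_c\Omega=0$ almost everywhere.*

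*(ii) If $G$ is semisimple and $\Omega$ is invariant under an infinite normal subgroup of $\Gamma$, then $F_c^*\Omega=\Omega$.*

**Remark 5.** The proof of Theorem 4 works for any measurable tensor field. Together with Theorem 2 it shows, for instance, that when $G$ is semisimple and nontrivial no infinite normal subgroup preserves a measurable Riemannian metric on $X$.

*Proof of Theorem 1.* (i) Let $\Omega$ be $\Gamma$-invariant. By Theorems 4(i) and 2, for almost every $x$ the form $\Omega_x$ is annihilated by all the Lie algebras listed in Theorem 2.

We apply the first fundamental theorem for the symplectic group [W]. For $i\ge1$, the invariants in $\Lambda^*H_i^*$ are the polynomials in $\omega|_{H_i}$. The invariants in $\Lambda^*H_0^*$ are the polynomials in the $\omega_q$ with $q$ a symmetric form on $\mathfrak z$. The algebras act on different summands, so $\Omega_x$ is a polynomial in the $(\omega_q)_x$.

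The linear relations between monomials in the $\omega_q$ are the same at every point, since the dimensions of the $H_i$ are constant. Thus $\Omega=\sum f_j\Omega_j$, where the $\Omega_j$ are pointwise independent monomials. The measurable functions $f_j$ are $\Gamma$-invariant, hence constant by (B).

(ii) By Theorem 4(ii), an $N$-invariant form is invariant under a set of generators of $\Gamma$. Now apply (i).

(iii) Ergodicity is the case of degree zero in (ii). Applying it to $G\times G$ shows that $N$ is ergodic on $X\times X$, which is weak mixing. ∎

## 2. Generic representations

### 2.1 The results

Since $R$ is connected, an analytic linear map depending on $\rho\in R$ has maximal rank almost everywhere. It is therefore enough to test ranks at one representation. Also, a property that holds almost everywhere can be imposed on all the $\Gamma$-translates of $x$ at once.

Put $\mathfrak t'=\mathfrak t_1\oplus\dots\oplus\mathfrak t_s$ and $\mathfrak m=\mathfrak t^\perp$. Let $\sigma\in G$ normalize $T$ and induce a Coxeter element $w$ of the Weyl group. It is classical that $1-w$ is invertible on $\mathfrak t'$ and that $w$ has exactly $\dim\mathfrak t'$ orbits on the roots [Bk, Ch. VI, §1.11]. The next lemma is essentially due to Kostant [K].

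**Lemma 6.** *Every element $\sigma t$, with $t\in T$, is regular. As $t$ runs over any dense subset of $T$, the spaces $\mathfrak g^{\sigma t}$ span $\mathfrak z\oplus\mathfrak m$.*

**Lemma 7.** *The maps $R\to G^2$ given by $\rho\mapsto(\rho(a_1),\rho(b_1))$ and by $\rho\mapsto(\rho(b_1),\rho(a_2))$ pull back null sets to null sets. In particular, for almost every $x$ and every curve $c$, we have $x\in X_c$ and $\exp\theta_c(x)$ generates a dense subgroup of $T$.*

**Proposition 8.** *For almost every $x$, the spaces $Y_c\mathfrak t$, over all curves $c$, span $T_xX$.*

### 2.2 Proof of Lemmas 6 and 7

*Proof of Lemma 6.* The fixed space of $\mathrm{Ad}_{\sigma t}$ in $\mathfrak t$ is $\mathfrak z$. This map permutes cyclically the complex root spaces belonging to each $w$-orbit. So each orbit contributes at most one fixed line, and a vector spanning that line has a nonzero component in every root space of the orbit.

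Every centralizer has dimension at least $r$. Hence each orbit contributes exactly one line, and $\sigma t$ is regular.

It follows that $\mathfrak g^{\sigma t}$ depends continuously on $t$, so we may let $t$ run over all of $T$. The span is then $T$-invariant, because conjugation by $T$ preserves the coset $\sigma T$. Its complexification therefore contains every root space. ∎

We now construct the test representation. Write the label of our component as $z=\exp Z$ in the universal cover of $[G,G]$, with $Z\in\mathfrak t'$. Choose $Z_1,\dots,Z_g\in\mathfrak t$ such that
$$(1-w)(Z_1+\dots+Z_g)=Z$$
and each $A_i=\exp Z_i$ generates a dense subgroup of $T$. This is possible because $g\ge2$: fix the sum and choose $Z_1,\dots,Z_{g-1}$ generically. Set
$$\rho_0(a_i)=A_i,\qquad\rho_0(b_i)=\sigma\qquad(1\le i\le g).$$
Since $[A_i,\sigma]=\exp((1-w)Z_i)$, this is a representation with label $z$. It is irreducible, so $\rho_0\in R$.

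*Proof of Lemma 7.* Consider the differential at $\rho_0$ of the relator map $G^{2g}\to[G,G]$.

Multiplying $\rho_0(a_i)$ by $\exp(\varepsilon\xi)$, with $\xi\in\mathfrak t$, produces the vector $(1-w)\xi$. These vectors fill $\mathfrak t'$.

Multiplying $\rho_0(b_j)$ on the left by $\exp(\varepsilon\eta)$, with $\eta\in\mathfrak m$, produces $(1-\mathrm{Ad}_{\sigma A_j^{-1}\sigma^{-1}})\eta$, up to the action of a fixed element of $T$. These vectors fill $\mathfrak m$.

So any one variable $a_i$, together with any one variable $b_j$, already makes the differential surjective. Using $(a_2,b_2)$ for the first map and $(a_1,b_2)$ for the second, we see that both maps are submersions at $\rho_0$. They are then submersions almost everywhere, and the lemma follows. ∎

### 2.3 Proof of Proposition 8

By (2), we must show that the kernels of the $d\theta_c$ have zero intersection. By (1), the class $[u]$ lies in the kernel of $d\theta_c$ if and only if
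$$u(c)\perp\mathfrak g^{\rho(c)}.\tag{4}$$
Every coboundary $\partial y(x)=y-\mathrm{Ad}_{\rho(x)}y$ satisfies (4). We use the words
$$a_i,\qquad b_ia_i^m,\qquad (b_ia_i^m)^{-1}a_{i+1},\qquad b_i^{-1}a_{i+1}b_{i+1}\qquad(m\in\mathbb Z).\tag{5}$$
Each is a subword of the relator, possibly after the twist $b_i\mapsto b_ia_i^m$. It is therefore represented by a side or a diagonal of a fundamental polygon, and so it is simple. It is nonzero in homology, so it is a curve. By Lemma 6, its image under $\rho_0$ is regular.

*Claim. At $\rho_0$, a cocycle $u$ satisfying (4) for all the words (5) is a coboundary.*

Fix $i$. Since $u(a_i)\perp\mathfrak t$, we can subtract a coboundary and assume that $u(a_i)=0$. Then $u(b_ia_i^m)=u(b_i)$ for all $m$, and Lemma 6 gives $u(b_i)\in\mathfrak t'=(1-w)\mathfrak t$. Subtracting $\partial y$ for a suitable $y\in\mathfrak t$ makes $u(b_i)$ vanish too. Thus the original cocycle agrees with some coboundary $\partial y_i$ on $\langle a_i,b_i\rangle$.

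Now subtract $\partial y_i$ and put $y=y_{i+1}-y_i$ and $A=A_{i+1}$. For $x=(b_ia_i^m)^{-1}$ we have
$$u(xa_{i+1})=\mathrm{Ad}_{\rho_0(x)}(y-\mathrm{Ad}_Ay).$$
If $\zeta\in\mathfrak g^{\rho_0(x)A}$, then $\mathrm{Ad}_{\rho_0(x)}^{-1}\zeta=\mathrm{Ad}_A\zeta$. Condition (4) therefore reads
$$\langle\mathrm{Ad}_A\zeta-\zeta,\,y\rangle=0.$$
As $m$ varies, these vectors $\zeta$ span $\mathfrak z\oplus\mathfrak m$, by Lemma 6. Since $\mathrm{Ad}_A-1$ is invertible on $\mathfrak m$, we obtain $y\in\mathfrak t$.

Finally,
$$u(b_i^{-1}a_{i+1}b_{i+1})=w^{-1}(1-w)y.$$
This vector lies in $\mathfrak t$, and by (4) it is orthogonal to $\mathfrak t$. So $y\in\mathfrak z$ and $\partial y_{i+1}=\partial y_i$. The claim follows.

Finitely many of the words (5) suffice in the claim. To pass to a generic $\rho$, put
$$p_h(\lambda)=\frac{\det(\lambda-\mathrm{Ad}_h)}{(\lambda-1)^r},\qquad P(h)=p_h(\mathrm{Ad}_h).\tag{6}$$
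The operator $P(h)$ is analytic in $h\in G$. For regular $h$ it is the orthogonal projection onto $\mathfrak g^h$, multiplied by $p_h(1)\neq0$.

The linear map $u\mapsto\big(P(\rho(c))u(c)\big)_c$, over our finitely many words, depends analytically on $\rho$ and vanishes on coboundaries. It has rank $\dim X$ at $\rho_0$, and hence almost everywhere. ∎

## 3. The shears. Proof of Theorem 2

For a symmetric endomorphism $S$ of $\mathfrak t$, put $L_c(S)=Y_c\circ S\circ d\theta_c$. For two curves $c,d$, put
$$M_{cd}=d\theta_d\circ Y_c,\qquad S_{cd}=M_{cd}^{\,t}M_{cd}.$$
By (2) we have $d\theta_c\circ Y_d=-M_{cd}^{\,t}$. Moreover, any product $L_c(S)L_c(S')$ is zero. Expanding the brackets gives
$$\big[L_c,[L_c(S),L_d]\big]=L_c(S_{cd}S+SS_{cd}).\tag{7}$$

Let $\mathcal S$ be the space of symmetric endomorphisms of $\mathfrak t$ that vanish on $\mathfrak z$ and preserve each $\mathfrak t_i$. The following lemma is proved in the Appendix.

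**Lemma 9.** *For almost every $x$ the following hold.*

*(i) For each curve $c$, the operators $\mathrm{Id}-S_{cd}$ with $i(c,d)=1$ span $\mathcal S$.*

*(ii) If $i(c,d)=1$, then $Y_c\mathfrak t_i$ and $Y_d\mathfrak t_i$ are not $\omega$-orthogonal, for each $i\ge1$.*

*Proof of Theorem 2.* Fix a generic $x$, and let $\mathfrak l$ be the Lie algebra generated by the shears. Taking $S=\mathrm{Id}$ in (7) gives $L_c(S_{cd})\in\mathfrak l$. By Lemma 9(i),
$$L_c(S)\in\mathfrak l\qquad\text{for all }S\in\mathcal S.\tag{8}$$

The rest is the classical argument for groups generated by transvections. For $v\in T_xX$ put $E_v=\omega(v,\cdot)\,v$. Fix $i\ge1$ and consider the closed cone
$$C=\{v\in H_i: E_v\in\mathfrak l\}.$$
Applying (8) to $S=\langle\xi,\cdot\rangle\xi$, with $\xi\in\mathfrak t_i$, shows that $C$ contains $Y_c\mathfrak t_i$ for every curve $c$.

If $u,v\in C$, conjugating $E_v$ by $\exp(tE_u)$ shows that $v+t\,\omega(u,v)u\in C$ for all real $t$. Hence $u+v\in C$ whenever $\omega(u,v)\ne0$. Since $C$ is closed, it contains the sum of any two non-orthogonal linear subspaces that it contains.

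Any two curves are joined by a chain of curves in which consecutive ones intersect once. By Lemma 9(ii), $C$ contains the sum of all the spaces $Y_c\mathfrak t_i$. By Proposition 8 this sum is $H_i$. The operators $E_v$, with $v\in H_i$, span $\mathfrak{sp}(H_i)$, so $\mathfrak{sp}(H_i)\subset\mathfrak l$.

By (8), $\mathfrak l$ also contains $L_c(\mathrm{pr}_{\mathfrak z})=L_c-L_c(\mathrm{pr}_{\mathfrak t'})$. Up to sign this operator is $E_{[c]}\otimes\mathrm{Id}$ on $H_0$, where $[c]\in H^1(\Sigma,\mathbb R)$ is Poincaré dual to $c$. The same cone argument, applied in $H^1(\Sigma,\mathbb R)$, gives the remaining subalgebra. ∎

## 4. Properties of the rotation vectors. Proof of Theorem 3

In this section $G$ is semisimple. Let $V$ be the irreducible unitary representation of $G$ whose highest weight is the sum of the positive roots. It has finite kernel. For a curve $d$, put $\chi_d(x)=\mathrm{tr}_V\,\rho(d)$.

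Extend $c$ to a pants decomposition $c_1=c,c_2,\dots,c_{3g-3}$ in which every pair of pants has connected complement. For instance, take as dual graph a cycle of length $2g-2$ with opposite vertices joined. All the $c_j$ are nonseparating. The actions $\tau^{c_j}$ commute, and together they define an action $\tau$ of $T^{3g-3}$ on $\bigcap_jX_{c_j}$.

The next lemma looks at an extreme Fourier coefficient, as Charles and Marché [CM] did for $SU(2)$.

**Lemma 10.** *Suppose that $i(c,d)>0$. For almost every $x$ and every nonzero $\xi\in\mathfrak t$, the function*
$$t\longmapsto\big((Y_c\xi)\chi_d\big)(\tau_tx)$$
*is a nonzero trigonometric polynomial on $T^{3g-3}$.*

*Proof.* Put $d$ in minimal position with the $c_j$. Let $p_1,\dots,p_m$ be the successive crossings, where $p_l$ lies on $c_{j_l}$ and has sign $\varepsilon_l=\pm1$. At $p_l$ choose a frame of the flat bundle in which the holonomy of $c_{j_l}$ is $\exp\theta_{c_{j_l}}$. Such a frame is unique up to $T$.

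Let $M_l\in G$ be the parallel transport along $d$ from $p_l$ to $p_{l+1}$, written in these frames. Then
$$\chi_d(\tau_tx)=\mathrm{tr}_V\big(M_m\,t_{j_m}^{\varepsilon_m}\cdots M_1\,t_{j_1}^{\varepsilon_1}\big).\tag{9}$$

*Claim. For almost every $x$ we have $\langle M_lv,v'\rangle\neq0$ for all $l$ and all extreme weight vectors $v,v'$ of $V$.*

Since $V$ is irreducible, each function $M\mapsto\langle Mv,v'\rangle$ is a nonzero analytic function on $G$. The union $\mathcal Z$ of their zero sets is null, and it is invariant under left and right multiplication by $T$.

The arc from $p_l$ to $p_{l+1}$ is an essential simple arc in a pair of pants $Q$. Let $h,h'\in\pi_1(Q,p_l)$ be the boundary loops at its two ends, the second being carried back along the arc. Write $\rho(h)=k\exp(\theta)k^{-1}$ and $\rho(h')=k'\exp(\theta')k'^{-1}$ with $\theta,\theta'\in\mathfrak a$. Up to $T$ on both sides, $M_l=k'^{-1}k$. There are two cases.

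- The arc joins different boundary circles. Then $(h,h')$ is a free basis of $\pi_1(Q)$. For Haar distributed $(\rho(h),\rho(h'))$, the cosets $kT$ and $k'T$ are independent and uniform.
- The arc returns to the same circle. Then $h'=yhy^{-1}$ for a free basis $(h,y)$, and we can take $M_l=k^{-1}\rho(y)^{-1}k$. For Haar distributed $(\rho(h),\rho(y))$, this element is Haar distributed.

In both cases, $M_l\notin\mathcal Z$ for almost every homomorphism $\pi_1(Q)\to G$.

It remains to see that restriction to $\pi_1(Q)$ pulls back null sets to null sets. A regular neighbourhood of $b_1\cup a_2$ is a pair of pants. Its complement is connected, because none of its boundary circles is null-homologous. It is therefore carried to $Q$ by a mapping class. Automorphisms of a free group of rank two preserve Haar measure on $G^2$, so Lemma 7 proves the claim.

Fix $x$ as in the claim and $\xi\ne0$. Expanding (9) in weight spaces gives one term for each sequence of weights $(\lambda_1,\dots,\lambda_m)$ of $V$. The frequency of that term is
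$$(\nu_1,\dots,\nu_{3g-3}),\qquad \nu_j=\sum_{l:\,j_l=j}\varepsilon_l\lambda_l.$$

Choose $\xi'$ in an open Weyl chamber whose closure contains $\xi$. For each $l$, let $\lambda_l$ be the unique weight that maximizes $\varepsilon_l\lambda(\xi')$. This sequence is the only one that maximizes $\sum_j\nu_j(\xi')$, so no other sequence has the same frequency. Extreme weight spaces are lines. The coefficient of this frequency is thus a product of numbers $\langle M_lv,v'\rangle$, and it is not zero.

The field $Y_c\xi$ multiplies this coefficient by $\sqrt{-1}\,\nu_1(\xi)$. Each $\lambda_l$ also maximizes $\varepsilon_l\lambda(\xi)$. The maximum is positive, because $\xi$ acts on $V$ as a nonzero traceless operator. Since $d$ crosses $c$, we conclude that $\nu_1(\xi)>0$. ∎

*Proof of Theorem 3.* (i) Suppose that the statement fails on a set of positive measure. There are only countably many characters of $T\times T$. Hence there is a pair $(\xi,\eta)\ne(0,0)$ such that
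$$\langle\xi,\theta_c\rangle+\langle\eta,\theta_d\rangle$$
is constant on a set of positive measure. By analyticity it is constant on a nonempty open set $O\subset X_c\cap X_d$. Exchanging $c$ and $d$ if necessary, we may assume that $\xi\neq0$.

By (2), $Y_c\xi=-Y_d\eta$ on $O$. The function $\chi_d$ is invariant under $\tau^d$, so $(Y_c\xi)\chi_d=0$ on $O$. For a generic $x\in O$, the trigonometric polynomial of Lemma 10 then vanishes near $t=1$. This is impossible.

(ii) Fix a generic $x$ and let $\xi$ be as in the statement. Since $\chi_e$ is a function of $\theta_e$, we have $(Y_c\xi)\chi_e=0$ at $x$ for all $e\in\Gamma_c\cdot d$.

The maps $\psi=\prod_jF_{c_j}^{n_j}$ belong to $\Gamma_c$ and preserve $Y_c\xi$. Also $\chi_d\circ\psi=\chi_e$ for some $e\in\Gamma_c\cdot d$. So $(Y_c\xi)\chi_d$ vanishes at all the points $\psi(x)$. By (3) and Lemma 7, these points are dense in the $\tau$-orbit of $x$. Lemma 10 gives $\xi=0$. ∎

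## 5. Invariant forms. Proof of Theorem 4

For a measurable form $\Omega$, define
$$(U_c\Omega)_x=\big((\tau^c_t)^*\Omega\big)_x\quad\text{at } t=\exp\theta_c(x).$$
Thus $U_c$ is pullback by $F_c$ with the shear removed. It commutes with $L_c$, and (3) gives the finite expansion
$$(F_c^n)^*\Omega=\sum_{k\ge0}\frac{n^k}{k!}\,U_c^nL_c^k\Omega.\tag{10}$$
Here $L_c^k$ is the $k$-th iterate of the derivation.

For a $\tau^c$-invariant Riemannian metric on $X_c$ we have $|U_c^n\Omega|=|\Omega|\circ F_c^n$. The distribution of this function does not depend on $n$. Consequently
$$n^{-1}U_c^n\Omega\to0\ \text{ in measure},\tag{11}$$
whereas $U_c^n\Omega\to0$ in measure only if $\Omega=0$. Convergence in measure does not depend on the choice of metric, because $\mu$ is finite.

*Proof of Theorem 4(i).* Suppose that the largest $m$ with $L_c^m\Omega\ne0$ is at least 1. Divide (10) by $n^m$. Since $(F_c^n)^*\Omega=\Omega$, it follows from (11) that $U_c^nL_c^m\Omega\to0$ in measure. Hence $L_c^m\Omega=0$, a contradiction. ∎

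The next lemma separates two twists by means of their rotation vectors.

**Lemma 11.** *Let $G$ be semisimple and $i(c,d)>0$. Let $\Omega,\Omega'$ be measurable forms such that $U_c^n\Omega-U_d^n\Omega'\to0$ in measure. Then, almost everywhere,*
$$U_c\Omega=\Omega=\Omega'=U_d\Omega'.$$

*Proof.* Fix a Riemannian metric on $X$ and put
$$\delta(x,t,t')=\min\Big\{1,\ \big|\big((\tau^c_t)^*\Omega\big)_x-\big((\tau^d_{t'})^*\Omega'\big)_x\big|\Big\}.$$
We claim that, for any two measurable forms,
$$\lim_{M\to\infty}\frac1M\sum_{n=1}^M\int_X\delta\big(x,\exp n\theta_c(x),\exp n\theta_d(x)\big)\,d\mu=\int_{X\times T\times T}\delta\,d\mu\,dt\,dt'.\tag{12}$$

For continuous forms, this follows from Theorem 3(i), Weyl's equidistribution theorem and dominated convergence. In general, by Lusin's theorem, $\Omega$ and $\Omega'$ each agree with a continuous form outside a set of measure less than $\varepsilon$. The maps $F_c^n$, $F_d^n$, $\tau^c_t$ and $\tau^d_{t'}$ all preserve $\mu$. Replacing the forms by the continuous ones therefore changes each integral in (12) by at most $2\varepsilon$. This proves (12).

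By hypothesis the left side of (12) is zero. So, for almost every $x$, the two functions
$$t\mapsto\big((\tau_t^c)^*\Omega\big)_x,\qquad t'\mapsto\big((\tau^d_{t'})^*\Omega'\big)_x$$
are essentially constant, with the same value.

Let $\bar\Omega_x$ be the essential value of the first function when it has one, and zero otherwise. The form $\bar\Omega$ is $\tau^c$-invariant at every point of $X_c$, so $U_c\bar\Omega=\bar\Omega$. By Fubini's theorem there is a $t$ with $(\tau_t^c)^*\Omega=\bar\Omega$ almost everywhere. Hence $\Omega=\bar\Omega$ almost everywhere. The same argument applies to $\Omega'$ and $\tau^d$. ∎

*Proof of Theorem 4(ii).* Let $N$ be the normal subgroup. We proceed in three steps. The use of the elements $F_c^nF_d^{-n}\in N$, with rationally independent rotation numbers, comes from [MW].

*Step I: there is a curve $d\in N\cdot c$ with $i(c,d)>0$.*

If $N$ fixed $c$ up to orientation, by normality it would fix every curve up to orientation. It would then commute with all the twists. This is impossible, because the centre of $\Gamma$ is finite. So there is a curve $d_0\in N\cdot c$ different from $c$ and from its reverse.

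If $i(c,d_0)>0$ we take $d=d_0$. Otherwise, choose a simple closed curve $f$ that is disjoint from $d_0$ and intersects $c$ essentially. Put $d=F_f(c)$. Then $i(c,d)=i(c,f)^2>0$, and
$$d\in F_f(N\cdot d_0)=N\cdot F_f(d_0)=N\cdot c.$$

By normality, every $e\in\Gamma_c\cdot d$ also belongs to $N\cdot c$. It satisfies $i(c,e)>0$.

*Step II: $U_c\Omega=\Omega$, and $L_c^k\Omega=L_e^k\Omega$ for all $k\ge0$ and all $e\in\Gamma_c\cdot d$.*

The twists $F_c$ and $F_e$ are conjugate by an element of $N$, so they are equal in $\Gamma/N$. Hence $(F_c^n)^*\Omega=(F_e^n)^*\Omega$ for all $n$. By (10),
$$\sum_{k\ge0}\frac{n^k}{k!}\Big(U_c^nL_c^k\Omega-U_e^nL_e^k\Omega\Big)=0.$$
Suppose that the terms with $k>m$ vanish for all $n$, as is the case for large $m$. Dividing by $n^m$ and using (11), we find that
$$U_c^nL_c^m\Omega-U_e^nL_e^m\Omega\to0\quad\text{in measure}.$$
By Lemma 11, $L_c^m\Omega=L_e^m\Omega$, and this form is fixed by $U_c$ and $U_e$. So the term with $k=m$ vanishes too. Descending induction down to $m=0$ completes this step.

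*Step III: $L_c\Omega=0$.*

Fix a generic $x$. Let $\mathfrak k$ be the Lie algebra generated by $L_c$ and the $L_e$, for $e\in\Gamma_c\cdot d$. By Step II,
$$L_e\big(L_c^k\Omega_x\big)=L_e^{k+1}\Omega_x=L_c^{k+1}\Omega_x.$$
Thus all the generators of $\mathfrak k$ preserve the span of the $L_c^k\Omega_x$, and they all act on it in the same way. Hence $[\mathfrak k,\mathfrak k]$ annihilates $\Omega_x$. It is enough to show that $L_c\in[\mathfrak k,\mathfrak k]$.

By Theorem 3(ii), there are finitely many curves $e\in\Gamma_c\cdot d$ for which $S=\sum_eS_{ce}$ is positive definite. Summing (7) over them gives
$$\Big[L_c,\Big[L_c(S^k),\sum_eL_e\Big]\Big]=2L_c(S^{k+1}).$$
By induction, $L_c(S^k)\in[\mathfrak k,\mathfrak k]$ for every $k\ge1$. Since $S$ is invertible, the Cayley–Hamilton theorem expresses $\mathrm{Id}$ as a linear combination of positive powers of $S$. Therefore $L_c=L_c(\mathrm{Id})\in[\mathfrak k,\mathfrak k]$.

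Steps II and III, together with (10), give $F_c^*\Omega=\Omega$. ∎

## Appendix. Proof of Lemma 9

By a change of coordinates we may take $c=a_1$. Put $A=\rho(a_1)$ and $B=\rho(b_1)$, and conjugate $\rho$ so that $A=\exp\theta_c$. For $d=b_1a_1^m$, the action $\tau^c_t$ multiplies $\rho(d)=BA^m$ on the right by $t$. By (1), $|M_{cd}\xi|$ is the length of the orthogonal projection of $\xi$ onto $\mathfrak g^{BA^m}$.

In particular $\mathrm{Id}-S_{cd}$ belongs to $\mathcal S$, and the same holds for any curve $d$ meeting $c$ once. By Lemma 7 and Weyl's integration formula, it suffices to fix $A$ generating a dense subgroup of $T$ and to prove the statements for almost every $B\in G$.

(ii) The Cartan subalgebra $\mathfrak g^B$ is a uniformly distributed conjugate of $\mathfrak t$. Being orthogonal to $\mathfrak t_i$ is a proper analytic condition on it. So $M_{cb_1}$ is almost surely nonzero on $\mathfrak t_i$, and (2) gives the statement.

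(i) Identify $\mathcal S$ with a space of quadratic forms on $\mathfrak t$. For regular $h\in G$, let $\Delta_h(\xi)$ be the squared distance from $\xi$ to $\mathfrak g^h$. For $d=b_1a_1^m$, the operator $\mathrm{Id}-S_{cd}$ corresponds to $\Delta_{BA^m}$.

It is enough to find one $B_0\in G$ and elements $t_1,\dots,t_p\in T$ such that the $B_0t_j$ are regular and the forms $\Delta_{B_0t_j}$ are a basis of $\mathcal S$. Indeed, by continuity we can then replace the $t_j$ by powers $A^{m_j}$. By (6), the determinant of the forms $\Delta_{BA^{m_j}}$ is a quotient of analytic functions of $B$. It is nonzero at $B_0$, and hence almost everywhere.

Take $B_0=\exp(\varepsilon\eta)$, where $\eta\in\mathfrak m$ has a nonzero component $\eta_\alpha$ in the real root plane of each positive root $\alpha$. For regular $t\in T$ and small $\varepsilon$, the implicit function theorem gives
$$\mathfrak g^{B_0t}=\mathrm{Ad}_{\exp\zeta}\,\mathfrak t,\qquad \zeta=\varepsilon(1-\mathrm{Ad}_t)^{-1}\eta+O(\varepsilon^2).$$
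Write $t^\alpha$ for the value at $t$ of the character attached to $\alpha$. Then
$$\Delta_{B_0t}(\xi)=\big|[\zeta,\xi]\big|^2+O(\varepsilon^3)=\varepsilon^2\sum_{\alpha>0}\frac{|\eta_\alpha|^2}{|1-t^\alpha|^2}\,\alpha(\xi)^2+O(\varepsilon^3).$$

The functions $t\mapsto|1-t^\alpha|^{-2}$ are linearly independent, because each one is unbounded near a point where the others are bounded. As $t$ varies, the leading terms therefore span the same space as the forms $\alpha^2$.

That space is all of $\mathcal S$. To see this, let $\alpha_j\neq\alpha_k$ be simple roots of the same factor. Let $\beta$ be the sum, possibly empty, of the simple roots lying strictly between them in the Dynkin diagram. The sum of the simple roots in a connected subdiagram is a root, and
$$2\alpha_j\alpha_k=(\beta+\alpha_j+\alpha_k)^2-(\beta+\alpha_j)^2-(\beta+\alpha_k)^2+\beta^2.$$
Thus the span of the $\alpha^2$ contains all the products of two simple roots of the same factor.

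Choose regular $t_1,\dots,t_p$ whose leading terms form a basis of $\mathcal S$. For small $\varepsilon\neq0$, the forms $\Delta_{B_0t_j}$ are also a basis. ∎
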